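\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{rk}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{$C^1$ stability of endomorphisms: a short proof in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iglesias, Portela and Rovella gave three necessary conditions for the $C^1$ stability of an endomorphism, and showed that on surfaces they are sufficient. A short proof of their theorem is given. The conjugacy comes from a single contraction, with no invariant foliations, fundamental domains or induction over basic pieces. The argument gives sufficiency in every dimension, as those authors conjectured.
\end{abstract}

\maketitle

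\section{Introduction}

A self map of a compact manifold is \emph{$C^1$ stable} if all the maps $C^1$ close to it are topologically conjugate to it. By theorems of J.~Robbin \cite{robbin}, C.~Robinson \cite{rob} and R.~Ma\~n\'e \cite{ma}, the stable diffeomorphisms are characterized by Axiom A and strong transversality. Among noninvertible maps, the expanding ones are stable \cite{sh} and the remaining Anosov endomorphisms are not \cite{mp,prz1}. Axiom A is therefore taken in a strong form.

\begin{defi}
A $C^1$ map $f$ with nonwandering set $\Omega$ satisfies Axiom A when:\\
(A1) $\Omega$ is hyperbolic;\\
(A2) $\Omega$ is the closure of the periodic points;\\
(A3) $f$ is one-to-one on each basic piece that is not expanding.
\end{defi}

A stable map has no critical points, and it satisfies Axiom A by the work of N.~Aoki, K.~Moriyasu and N.~Sumi \cite{ams} and of F.~Przytycki \cite{prz}. A further obstruction comes from the fact that several unstable manifolds can pass through one point. J.~Iglesias, A.~Portela and A.~Rovella \cite{ipr} showed that these must be in general position together with the stable manifold of the point. This is the \emph{Strong Transversality Condition}. They proved that the three conditions imply stability on surfaces, and conjectured that they do so in all dimensions.

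Their conjugacy is built by hand, along the lines of W.~de Melo \cite{dM}. Compatible unstable foliations are constructed piece by piece, their crossings are placed in fundamental domains of the sinks, and the map defined there is extended to the basins and then to their closure. P.~Berger and A.~Kocsard \cite{bk} later adapted the analytic method of Robbin and Robinson to endomorphisms. They need compatible families of invariant bundles, and they conjugate the inverse limits, not the maps.

The proof below needs neither foliations nor invariant bundles. Strong transversality gives a finite time inequality for covectors placed at $\dim M+1$ points. Helly's theorem turns it into an approximate right inverse of the linearized conjugacy equation, which takes care of all preorbits at once. This inverse is a \emph{finite} sum with $C^1$ coefficients, and for that reason the injectivity of the conjugacy is easy.

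Several ideas are borrowed. The use of a right inverse, and of a Lipschitz estimate along orbits for injectivity, is Robbin's, and the smoothing of the derivative is Robinson's. For diffeomorphisms, the reading of transversality as the absence of bounded cotangent orbits and the compactness argument that makes it uniform are found in Ma\~n\'e \cite{ma1,ma2}. Convex finite time problems and partitions of unity have also been used by S.~Tikhomirov \cite{tik}, to construct semiconjugacies for diffeomorphisms of Banach spaces. For necessity we keep the strategy of \cite{ipr} (see also \cite{F,br}), which compares a generic perturbation with a degenerate one; here both come from one lemma. As in \cite{ipr}, the necessity of Axiom A is quoted from \cite{ams,prz}. No result of \cite{ipr} and no stability theorem is used.

\begin{thm}\label{main}
An endomorphism $f$ of a compact manifold $M$, of any dimension, is $C^1$ stable if and only if
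\begin{enumerate}
\item it has no critical points,
\item it satisfies Axiom A, and
\item it satisfies the Strong Transversality Condition.
\end{enumerate}
\end{thm}

\section{Definitions}

The manifold $M$ is smooth, compact, connected and without boundary, and $d=\dim M$. It is embedded in some $\R^q$ and carries the induced Riemannian metric. In this section $f$ is an Axiom A map without critical points. In particular it is a finite covering.

A \emph{preorbit} of $z$ is a sequence $\bar z=(z_n)_{n\ge0}$ with $z_0=z$ and $f(z_{n+1})=z_n$. Put
\begin{equation}\label{spaces}
\begin{aligned}
E^s(z)&=\{v\in T_zM:\ |Df^n_z v|\to0\},\\
E^u(\bar z)&=\{v\in T_zM:\ |(Df^n_{z_n})^{-1}v|\to0\}.
\end{aligned}
\end{equation}
Let $W^s_\epsilon(z)$ be the set of points whose forward orbit stays $\epsilon$-close to that of $z$, and $W^u_\epsilon(\bar z)$ the set of points having a preorbit that stays $\epsilon$-close to $\bar z$. We write $W^s(z)$ and $W^u(\bar z)$ for the \emph{germs} at $z$ of these sets, with $\epsilon$ small. Conjugacies preserve these germs.

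\medskip\noindent
\emph{Properties of stable and unstable sets.} We use the following standard facts \cite{prz1,prz}. The set $\Omega$ is a finite disjoint union of compact basic pieces $\Lambda=f(\Lambda)$. Each forward orbit, and each preorbit, is asymptotic to one contained in $\Omega$. For $x\in\Omega$ and a preorbit $\bar x$ of $x$ in $\Omega$, one has $T_xM=E^s(x)\oplus E^u(\bar x)$. The local manifolds $W^s_\epsilon(x)$ and $W^u_\epsilon(\bar x)$ are discs, as smooth as $f$, which vary continuously in the $C^1$ topology with $x$ and $\bar x$. Preorbits are given the topology of termwise convergence.

By (A2), periodic preorbits are dense among the preorbits in $\Omega$. Transporting the local discs by a fixed iterate of $f$, one obtains for every $z\in M$ and every preorbit $\bar z$ of $z$:
\begin{enumerate}
\item[(P1)] $W^s(z)$ and $W^u(\bar z)$ are germs of $C^1$ submanifolds, with tangent spaces $E^s(z)$ and $E^u(\bar z)$.
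\item[(P2)] There are points $y\to z$ whose orbits converge to periodic orbits, with $E^s(y)\to E^s(z)$. There are preorbits $\bar y\to\bar z$ that converge to periodic orbits, with $E^u(\bar y)\to E^u(\bar z)$.
\end{enumerate}

Subspaces $E_0,\dots,E_r$ of a vector space are \emph{in general position} if $\codim\bigcap E_i=\sum\codim E_i$. Equivalently, covectors $\eta_i$ that vanish on $E_i$ can have sum zero only if all of them are zero.

\begin{defi}\label{stc}
The Strong Transversality Condition holds if, for every $z\in M$ and all distinct preorbits $\bar z^1,\dots,\bar z^r$ of $z$, the spaces
$$E^s(z),\ E^u(\bar z^1),\ \dots,\ E^u(\bar z^r)$$
are in general position.
\end{defi}

\begin{rk}\rm
This joins the two clauses of \cite[Definition 3]{ipr}: the unstable spaces are in general position, and their intersection is transverse to $E^s(z)$. That definition is worded in terms of the saddle pieces. Preorbits that converge to expanding pieces have $E^u(\bar z)=T_zM$, so they make no difference. A preorbit that converges to an attractor lies in it. Such a preorbit is counted here, as it is in \cite{ipr} (see the proof of Remark 1 there).
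\end{rk}

\section{Necessary conditions}

Let $f$ be $C^1$ stable, and let $\mathcal U$ be an open neighborhood of $f$ made of maps conjugate to $f$. All the maps in $\mathcal U$ are stable.

\medskip\noindent
\emph{Proof that there are no critical points.}
Suppose that $f$ has one. Replacing $f$ near it by its affine part in charts gives a map in $\mathcal U$ that is constant on an arc. Then every map in $\mathcal U$ is constant on some arc.

Consider the boundary spheres of a countable basis of coordinate balls. Every arc meets their union in infinitely many points, since every subarc meets it. Let $\Delta$ be the diagonal of $M^{d+1}$. By the multijet transversality theorem \cite[II.4.13]{gg}, for a generic smooth $g$ the map
$$(x_0,\dots,x_d)\mapsto(x_0,\dots,x_d,g(x_0),\dots,g(x_d)),$$
defined on tuples of distinct points, is transverse to $\Sigma_0\times\dots\times\Sigma_d\times\Delta$ for all choices of spheres $\Sigma_i$. These submanifolds have codimension $d+1+d^2>d(d+1)$, so the map misses them. Hence $g$ is constant on no arc, a contradiction. \qed

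\medskip\noindent
\emph{Axiom A.}
The periodic points of the maps in $\mathcal U$ are hyperbolic, by the argument of Franks \cite{F}: otherwise a perturbation has infinitely many points of some period, while a generic map has finitely many. By \cite{ams}, (A1) and (A2) hold in the $C^1$ interior of the set of maps whose periodic points are hyperbolic and whose nonwandering critical points are sinks. By \cite{prz}, a stable covering that satisfies (A1) and (A2) satisfies (A3). So every map in $\mathcal U$ satisfies Axiom A.

\medskip\noindent
\emph{The Strong Transversality Condition.}
Call an open set $V$ \emph{wandering} for $g$ if $g^k(V)\cap V=\emptyset$ for all $k\geq1$. In such a set the unstable manifolds can be moved independently.

\begin{lemma}\label{move}
Let $V$ be a wandering coordinate ball for $g\in\mathcal U$, let $n\ge1$, and let $V_1,\dots,V_s$ be the components of $g^{-n}(V)$. Given compactly supported diffeomorphisms $\tau_1,\dots,\tau_s$ of $V$, put
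$$g_\tau=g\circ(g^n|_{V_j})^{-1}\circ\tau_j\circ g^n\ \text{ on }V_j,\qquad g_\tau=g\ \text{ elsewhere.}$$
Then $g$ and $g_\tau$ have the same periodic orbits, and the same forward orbits of points of $V$. Moreover $g_\tau^{-n}(V)=g^{-n}(V)$, the points of this set have the same preorbits for both maps, and $g_\tau^n=\tau_j\circ g^n$ on $V_j$.

Thus the stable germs in $V$ do not change, and the unstable germs of the preorbits with $z_n\in V_j$ are replaced by their images under $\tau_j$.
\end{lemma}

\begin{proof}
No $g$-orbit visits $W=g^{-n}(V)$ twice. We have $g_\tau=g\circ\tau$, where the diffeomorphism $\tau$ preserves $W$ and is the identity outside it. So $g_\tau^k=g^k\circ\tau$ on $W$ for all $k\geq1$, and no $g_\tau$-orbit visits $W$ twice either. Hence periodic orbits, forward orbits from $V$, and the strict past of a point of $W$ lie outside $W$, where the two maps agree. Finally $g^n_\tau=\tau_j\circ g^n$ maps $V_j$ onto $V$. As the coverings $g^n$ and $g_\tau^n$ have the same number of sheets, $V$ has no other preimages.
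\end{proof}

\begin{defi}
A configuration of $g\in\mathcal U$ at a point $z\notin\Omega(g)$ is a list of germs $W_0,\dots,W_r$ at $z$ of the following kind. For $i\ge1$, $W_i=W^u(\bar z^i)$, where the $\bar z^i$ are distinct preorbits of $z$. The germ $W_0$ is $W^s(z)$; if some iterate of $z$ lies in $\Omega(g)$, the choice $W_0=\{z\}$ is also allowed.

The configuration is transverse if the spaces $T_zW_i$ are in general position. It is periodic if the $\bar z^i$ and the forward orbit of $z$ converge to periodic orbits and, in the case $W_0=\{z\}$, some iterate of $z$ is periodic.
\end{defi}

\begin{lemma}\label{generic}
For some $g\in\mathcal U$, all periodic configurations are transverse.
\end{lemma}

\begin{proof}
Fix a coordinate ball $V$, a compact ball $K\subset V$ and $n\ge1$. Let $\mathcal B$ be the set of $g\in\mathcal U$ for which $V$ is wandering and which have, at a point of $K$, a nontransverse periodic configuration with $z^1_n,\dots,z^r_n$ distinct. Countably many sets of this kind contain all the maps for which the conclusion fails. By Baire's theorem, it suffices to show that $\mathcal B$ has empty interior and is a countable union of closed sets.

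If $\mathcal B$ had interior points, one of them would be a smooth map $g$. Apply Lemma \ref{move} with $\tau_j(y)=y+\beta(y)t_j$, where the bump function $\beta$ equals $1$ near $K$ and the $t_j\in\R^d$ are small. The map $g$ has countably many periodic points. So the germs of any configuration of $g_\tau$ as above are germs of
$$D_0,\ D_1+t_{j_1},\ \dots,\ D_r+t_{j_r},$$
where the $j_i$ are distinct and the $D_i$ belong to a countable family of smooth submanifolds of $V$ that does not depend on $t$. These are in general position at all common points if $(t_{j_1},\dots,t_{j_r})$ is a regular value of
$$D_0\times\dots\times D_r\to(\R^d)^r,\qquad(y_0,\dots,y_r)\mapsto(y_0-y_1,\dots,y_0-y_r).$$
By Sard's theorem $g_\tau\notin\mathcal B$ for almost every small $t$, a contradiction.

A periodic point of a map in $\mathcal U$ has a continuation over a closed neighborhood of that map, with compact local stable and unstable discs that vary continuously in the $C^1$ topology. By separability, countably many continuations account for all the periodic points of all the maps in $\mathcal U$. Choose continuations $p_0,\dots,p_r$, an integer $k\ge n$, and one of the two types of $W_0$. Add two requirements to the definition of $\mathcal B$:
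\begin{itemize}
\item $g^k(z)$ lies in the stable disc of $p_0$, or equals $p_0$, according to the type;
\item $z^i_k$ lies in the unstable disc of $p_i$, and from there on $\bar z^i$ follows the periodic preorbit of $p_i$.
\end{itemize}
The resulting set of maps is closed. Indeed, $K$ and the discs are compact, distinct preimages under $g^n$ stay apart, and both the failure of general position and the wandering property of the open set $V$ pass to limits. These countably many closed sets have union $\mathcal B$.
\end{proof}

\begin{lemma}\label{all}
Every configuration of $f$ is transverse.
\end{lemma}

\begin{proof}
Suppose that the spaces $E_i=T_zW_i$ are not in general position. Take a wandering coordinate ball $V$ around $z$, and $n$ such that the points $z^i_n$ lie in distinct components $V_i$ of $f^{-n}(V)$.

By (P2) there are germs $W_i'$ at points $y^i$, with $(y^i,T_{y^i}W_i')$ as close to $(z,E_i)$ as we wish, of the following kind. For $i\geq1$, $W'_i$ is the unstable germ of a preorbit whose $n$-th term is in $V_i$ and which converges to a periodic orbit. The germ $W_0'$ is the stable germ of a point whose orbit converges to a periodic orbit. In the case $W_0=\{z\}$, $f^k(z)\in\Omega$, take instead $W'_0=\{y^0\}$ with $f^k(y^0)$ periodic; this is possible by (A2), since $f^k$ is open.

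There are diffeomorphisms $\sigma_i$, supported in a fixed compact subset of $V$ and $C^1$ close to the identity, that carry $W_i'$ to the germ of $z+E_i$ at $z$. To get them, first bring $(y^i,T_{y^i}W'_i)$ to $(z,E_i)$ by a cut off affine map. In coordinates $(a,b)\in E_i\times E_i^\perp$ centered at $z$, the germ becomes the graph of a function $\varphi$ with $\varphi(0)=0$ and $D\varphi(0)=0$. It is flattened by $(a,b)\mapsto(a,b-\beta(a/s,b/s)\varphi(a))$, where $\beta$ is a bump function equal to $1$ near $0$. This map tends to the identity in $C^1$ as $s\to0$.

Apply Lemma \ref{move} with $\tau_i=\sigma_0^{-1}\sigma_i$ for $1\le i\le r$, and the identity for the other components. The map $f_\tau\in\mathcal U$ has a periodic configuration at $y^0$, with germs $\sigma_0^{-1}(z+E_i)$. Their intersection is a germ of submanifold of codimension less than $\sum\codim E_i$. A conjugacy to the map $g$ of Lemma \ref{generic} preserves periodic configurations and the dimensions of all these germs. But in a transverse configuration the codimensions add. This is a contradiction.
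\end{proof}

Lemma \ref{all} gives the condition of Definition \ref{stc} at every $z\notin\Omega$. Now let $z$ lie in a basic piece $\Lambda$. If a preorbit $\bar z$ has a term $z_k\notin\Omega$, then the configuration $\{z_k\}$, $W^u(z_k,z_{k+1},\dots)$ is transverse, which forces $E^u(\bar z)=T_zM$. The other preorbits of $z$ lie in $\Lambda$. If $\Lambda$ is expanding, they too have $E^u(\bar z)=T_zM$. If it is not, there is just one of them by (A3), and its unstable space is complementary to $E^s(z)$. So the condition holds at $z$ as well, and necessity is proved.

\section{Examples}

A map $f$ without critical points acts on continuous vector fields by
$$Tv(x)=(Df_x)^{-1}v(f(x)),$$
and the linear part of the conjugacy equation is $I-T$. We shall look for a decomposition
$$T^N=A+T^{2N}B$$
with $A$ and $B$ small for the uniform norm. Every power of $T$ agrees with $I$ modulo the range of $I-T$, so this gives an approximate right inverse of $I-T$.

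In the simplest cases it can be written down, for $N$ large. For an expanding map take $B=0$. For an Anosov diffeomorphism with projections $P^s$ and $P^u$, take $A=T^NP^u$ and $B=T^{-N}P^s$. For the north--south diffeomorphism of a sphere, take $A=T^N(1-\chi)$ and $B=T^{-N}\chi$, where $\chi$ is any continuous function equal to $1$ near the sink and to $0$ near the source. The last example shows that no invariant splitting is required.

\section{Sufficient conditions}

In this section $f$ satisfies conditions (1)--(3) of Theorem \ref{main}.

\subsection{Transversality in finite time.}

Let $\mathcal M$ be the set of covector fields $\mu$ on $M$ that vanish outside a set of at most $d+1$ points. Put
$$\|\mu\|=\sum_x|\mu(x)|,\qquad\langle\mu,v\rangle=\sum_x\mu(x)v(x),$$
$$f_*\mu(z)=\sum_{f(x)=z}\mu(x)\circ(Df_x)^{-1}.$$
Then $f_*\mathcal M\subset\mathcal M$ and $\langle f_*\mu,v\rangle=\langle\mu,Tv\rangle$. Also $\|f_*\mu\|\le\kappa\|\mu\|$ for a constant $\kappa\ge1$. Transversality is used only in the next lemma.

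\begin{lemma}\label{bounded}
A bounded sequence $(\mu_n)_{n\in\Z}$ in $\mathcal M$ with $f_*\mu_n=\mu_{n+1}$ is zero.
\end{lemma}

\begin{proof}
The cardinality of the support of $\mu_n$ is at most $d+1$ and does not increase with $n$. So it is constant for $n\le n_0$, and up to time $n_0$ the map $f$ sends each support bijectively onto the next. If the sequence is not zero, it follows that there are finitely many distinct full orbits $(x^i_n)_{n\in\Z}$, and nonzero covectors $\eta^i_n$ at $x^i_n$ with $\eta^i_n=\eta^i_{n+1}\circ Df$, such that
$$\mu_n(x)=\sum_{i:\ x^i_n=x}\eta^i_n\qquad\text{for all $n$ and $x$.}$$
Shift the time so that any two of these orbits that ever merge have done so by time $0$. Keep only those with $x^i_0=z$, where $z=x^1_0$. They define distinct preorbits $\bar z^i$ of $z$.

Each $\eta^i_n$ is bounded as $n\to-\infty$, so $\eta^i_0$ vanishes on $E^u(\bar z^i)$ by \eqref{spaces}. The sum $\sum_i\eta^i_n=\mu_n(f^n(z))$ is bounded for $n\ge0$, so $\sum_i\eta^i_0$ vanishes on $E^s(z)$. This contradicts general position.
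\end{proof}

\begin{lemma}\label{three}
For every $\epsilon>0$ there is $N\geq1$ such that
$$\|f_*^N\mu\|\le\epsilon\big(\|\mu\|+\|f_*^{2N}\mu\|\big)\qquad\text{for all }\mu\in\mathcal M.$$
\end{lemma}

\begin{proof}
We first find $m\ge1$ such that
\begin{equation}\label{half}
\|f_*^m\mu\|\le\tfrac12\max_{0\le n\le2m}\|f_*^n\mu\|\qquad\text{for all }\mu\in\mathcal M.
\end{equation}
If there is none, then for each $m$ there is a piece of $f_*$-orbit $(\mu^m_n)_{|n|\le m}$ in $\mathcal M$ with $\|\mu^m_0\|=1$ and $\|\mu^m_n\|\le2$. Choose $x^m$ with $|\mu^m_0(x^m)|\ge1/(d+1)$. Along a subsequence, $x^m\to x$. For $n\in\Z$ let
$$X_n=\{y:\ f^k(y)=f^{k+n}(x)\text{ for all large }k\}.$$
These sets are countable, and $f^{-1}(X_{n+1})=X_n$.

As $f$ is a covering, each $y\in X_n$ has a continuation $y^m\to y$, defined for large $m$ by $f^k(y^m)=f^{k+n}(x^m)$. Another choice of $k$ changes only finitely many terms. For $z\in X_{n+1}$ and $m$ large, the preimages of $z^m$ are the continuations of the preimages of $z$.

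By a diagonal argument we may assume that $\mu_n(y)=\lim_m\mu^m_n(y^m)$ exists for all $n$ and all $y\in X_n$. Put $\mu_n=0$ outside $X_n$. Then $\mu_n\in\mathcal M$, $\|\mu_n\|\le2$, $f_*\mu_n=\mu_{n+1}$ and $\mu_0(x)\ne0$. This contradicts Lemma \ref{bounded} and proves \eqref{half}.

Now let $N=km$, $s_n=\|f_*^n\mu\|$ and $s=\max\{s_n:0\le n\le2N+m\}$. By \eqref{half} and induction on $j$,
$$s_n\le2^{-j}s\qquad\text{for }\ jm\le n\le2N+m-jm.$$
The case $j=1$ shows that the maximum $s$ is attained at some $n<m$ or $n>2N$. Hence $s\le\kappa^m(s_0+s_{2N})$. The case $j=k$ then gives $s_N\le2^{-k}\kappa^m(s_0+s_{2N})$, and it remains to take $k$ large.
\end{proof}

\subsection{The linearized equation.}

Two classical facts are needed. By Helly's theorem, finitely many convex subsets of $\R^d$ have a common point if every $d+1$ or fewer of them do. By Auerbach's lemma, a $d$-dimensional subspace of a normed space is the range of a projection of norm at most $d$.

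\begin{lemma}\label{linear}
There are $N\ge1$ and linear maps $b(y):T_yM\to T_{f^N(y)}M$, of class $C^1$ in $y$, such that the operator
$$Bv(z)=\sum_{f^N(y)=z}b(y)v(y)$$
satisfies $\|B\|<1/4$ and $\|T^N-T^{2N}B\|<1/4$.
\end{lemma}

\begin{proof}
Take $N$ from Lemma \ref{three} with $\epsilon=1/(5(d+1))$. Fix $z\in M$, and let $Y_n$ be the space of vector fields on the finite set $f^{-n}(z)$, with the maximum norm. Thus $Y_0=T_zM$, and $T$ maps $Y_n$ to $Y_{n+1}$.

We claim that for each $v\in Y_N$ with $\|v\|\le1$ there is $u\in Y_0$ with
\begin{equation}\label{helly}
|u|\le\epsilon,\qquad|T^Nv(x)-T^{2N}u(x)|\le\epsilon
\end{equation}
for all $x\in f^{-2N}(z)$. For each $x$, \eqref{helly} defines a convex subset of $Y_0$. If the claim fails, then by Helly's theorem it already fails with $x$ restricted to a set $F$ of at most $d+1$ points. So $(T^Nv)|_F$ lies outside the compact convex set
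$$\{(T^{2N}u)|_F+e:\ |u|\le\epsilon,\ \|e\|\le\epsilon\}$$
of vector fields on $F$. A linear form separating them is an element $\mu\in\mathcal M$, supported in $F$, with
$$\|f_*^N\mu\|\ \ge\ \langle\mu,T^Nv\rangle\ >\ \epsilon\|f_*^{2N}\mu\|+\epsilon\|\mu\|.$$
This contradicts Lemma \ref{three} and proves the claim.

To make $u$ linear in $v$, give $Y_0\times Y_{2N}$ the maximum norm. Let $\Pi$ be a projection of norm at most $d$ onto $G=\{(u,T^{2N}u):u\in Y_0\}$, and define $B_z:Y_N\to Y_0$ by $\Pi(0,T^Nv)=(B_zv,T^{2N}B_zv)$. By the claim, $(0,T^Nv)$ is within $\epsilon\|v\|$ of $G$. Therefore
$$(I-\Pi)(0,T^Nv)=\big(-B_zv,\ T^Nv-T^{2N}B_zv\big)$$
has norm at most $(d+1)\epsilon\|v\|=\|v\|/5$.

As $z$ varies, the spaces $Y_n$ form $C^1$ vector bundles over $M$ with continuous norms. The conditions $\|B_z\|<1/4$ and $\|T^N-T^{2N}B_z\|<1/4$ are open in $(z,B_z)$ and convex in $B_z$, and they can be met at every $z$. A partition of unity gives a $C^1$ section $z\mapsto B_z$ that meets them everywhere. Its components are the maps $b(y)$.
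\end{proof}

\subsection{Construction of the conjugacy.}

Let $P_x$ be the orthogonal projection of $\R^q$ onto $T_xM$. Applying it first, we regard $T$ and $B$ as operators on $C^0(M,\R^q)$. The bounds of Lemma \ref{linear} remain valid, $b$ becomes a $C^1$ matrix function, and
$$Tv(x)=a(x)v(f(x)),\qquad a(x)=(Df_x)^{-1}P_{f(x)}.$$
Since $a$ is only continuous, we replace it by a nearby $C^1$ matrix function $c$. Put $Sv(x)=c(x)v(f(x))$ and
$$A=S^N-S^{2N}B,\qquad J=\sum_{n=0}^{N-1}S^n-\sum_{n=0}^{2N-1}S^nB.$$
The sums telescope:
\begin{equation}\label{inverse}
(I-S)J=I-A-B.
\end{equation}
Let $C\geq1$ bound the sum of the norms of the $3N$ terms of $J$, for all $c$ with $\|c-a\|\le1$. Put $\theta=1/(16C)$. Now fix $c$ such that $\|c-a\|<\theta$ and $\|A\|<1/4$.

Let $\pi$ be the nearest point retraction of a tubular neighborhood onto $M$, so that $D\pi_x=P_x$ for $x\in M$. The maps $g$ that are $C^1$ close to $f$ are injective on all balls of some fixed radius. Let $g_x^{-1}$ be the inverse of $g$ on the ball centered at $x$; its domain contains a ball of fixed radius around $f(x)$. For small $w\in\R^q$ define
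$$R_g(x,w)=g_x^{-1}\big(\pi(f(x)+w)\big)-x-c(x)w.$$
This function is $C^1$ in $(x,w)$, and it tends to $R_f$ in $C^1$ as $g\to f$. We have $R_f(x,0)=0$, hence $\partial_xR_f(x,0)=0$, while $\partial_wR_f(x,0)=a(x)-c(x)$. So there is $\rho>0$ such that, for all $g$ close to $f$ and $|w|,|w'|\le\rho$,
\begin{equation}\label{lip}
|R_g(x,w)-R_g(x',w')|\le\theta\big(\dist(x,x')+|w-w'|\big).
\end{equation}

Consider the following equation for $\xi\in C^0(M,\R^q)$:
\begin{equation}\label{fixed}
\xi(x)=(A+B)\xi(x)+R_g\big(x,J\xi(f(x))\big).
\end{equation}
On the ball $\|\xi\|\le\rho/C$, the right hand side has Lipschitz constant at most $1/2+\theta C<3/4$. Its value at $\xi=0$ tends to $0$ as $g\to f$. By the contraction principle, \eqref{fixed} has a solution $\xi$ for $g$ close to $f$, and $\|\xi\|\to0$ as $g\to f$.

Put $v=J\xi$ and $h(x)=x+v(x)$. By \eqref{inverse} and \eqref{fixed}, $(I-S)v(x)=R_g(x,v(f(x)))$, that is,
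$$h(x)=g_x^{-1}\big(\pi(h(f(x)))\big).$$
So $h$ takes its values in $M$, the retraction can be dropped, and
$$g\circ h=h\circ f.$$
The map $h$ is continuous, and it tends uniformly to the identity as $g\to f$.

\subsection{Injectivity of $h$.}

Below, $o(1)$ denotes quantities that tend to $0$ as $g\to f$. Let
$$Z=\{(x,x'):\ h(x)=h(x')\},\qquad\delta=\max_Z\dist(x,x').$$
Then $\delta=o(1)$, and we must prove that $\delta=0$. For $\zeta\in C^0(M,\R^q)$ write $[\zeta]=\max_Z|\zeta(x)-\zeta(x')|$.

If $(x,x')\in Z$, then $(f(x),f(x'))\in Z$. Moreover, let $y$ be a preimage of $x$, and $y'$ the preimage of $x'$ near $y$. The points $h(y)$ and $h(y')$ are close and have the same image under $g$, so $(y,y')\in Z$.

\begin{lemma}\label{osc}
If $L$ is $A$, $B$ or one of the terms of $J$, then $[L\xi]\le\|L\|\,[\xi]+o(1)\delta$.
\end{lemma}

\begin{proof}
Each of these operators has the form
$$L\zeta(x)=\sum_{y\in f^{-k}(f^n(x))}\ell(x,y)\zeta(y).$$
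Indeed, put $c_n(x)=c(x)c(f(x))\cdots c(f^{n-1}(x))$. For $S^n$ take $k=0$ and $\ell=c_n(x)$. For $S^nB$ take $k=N$ and $\ell=c_n(x)b(y)$. For $A$ take $n=2N$, $k=N$ and $\ell=-c_{2N}(x)b(y)$, adding $c_N(x)$ when $y=f^N(x)$.

Let $(x,x')\in Z$. Matching nearby points gives a bijection $y\mapsto y'$ between the terms of $L\xi(x)$ and those of $L\xi(x')$, and $(y,y')\in Z$ by the invariance just proved. In the case of $A$, it matches $f^N(x)$ with $f^N(x')$. Now
$$L\xi(x)-L\xi(x')=\sum_y\ell(x,y)\big(\xi(y)-\xi(y')\big)+\sum_y\big(\ell(x,y)-\ell(x',y')\big)\xi(y').$$
Choose a continuous $\zeta$, with $\|\zeta\|\le[\xi]$, that takes the value $\xi(y)-\xi(y')$ at each of the finitely many points $y$. The first sum is $L\zeta(x)$, so its norm is at most $\|L\|\,[\xi]$. The functions $c_n$ and $b$ are $C^1$ and do not depend on $g$, so the second sum is bounded by a constant times $\delta\|\xi\|$.
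\end{proof}

The lemma gives $[v]\le C[\xi]+o(1)\delta$. Together with \eqref{fixed} and \eqref{lip}, it also gives
$$[\xi]\le\tfrac12[\xi]+\theta\big(\delta+[v]\big)+o(1)\delta\le\tfrac34[\xi]+(\theta+o(1))\delta.$$
Hence
$$[v]\le(4C\theta+o(1))\delta=\big(\tfrac14+o(1)\big)\delta.$$
But $v(x)-v(x')=x'-x$ on $Z$, and $|x-x'|\ge\frac12\dist(x,x')$ for nearby points of $M$. So $[v]\ge\delta/2$. For $g$ close enough to $f$, this forces $\delta=0$.

Thus $h$ is injective. Its image is compact, and it is open by invariance of domain. So $h$ is a homeomorphism of $M$ that conjugates $f$ to $g$, and Theorem \ref{main} is proved. \qed

\section{Remarks and a question}

Section 5 uses only that $f$ is a covering for which the spaces \eqref{spaces} are in general position. By Section 3, this linear condition alone is therefore equivalent to the stability of a covering, and it implies Axiom A. For a diffeomorphism it reads $E^s(z)+E^u(z)=T_zM$, which is the criterion of \cite{ma1}. In that case Section 5 is a proof of the theorem of Robbin and Robinson.

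The operator $T$ is not defined at critical points, yet these are no obstruction to the stability of the inverse limit \cite{bk}.

\medskip\noindent
{\bf Question.} Is there a version of Lemma \ref{linear} on the inverse limit that yields the theorem of \cite{bk} for maps with critical points?

\begin{thebibliography}{99}

\bibitem{ams} N. Aoki, K. Moriyasu, N. Sumi, \emph{$C^1$-maps having hyperbolic periodic points}, Fund. Math. 169 (2001), 1--49.

\bibitem{bk} P. Berger, A. Kocsard, \emph{Structural stability of the inverse limit of endomorphisms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 1227--1253.

\bibitem{br} P. Berger, A. Rovella, \emph{On the inverse limit stability of endomorphisms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 463--475.

\bibitem{F} J. Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. 158 (1971), 301--308.

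\bibitem{gg} M. Golubitsky, V. Guillemin, \emph{Stable Mappings and Their Singularities}, Graduate Texts in Math. 14, Springer, 1973.

\bibitem{ipr} J. Iglesias, A. Portela, A. Rovella, \emph{$C^1$ stability of endomorphisms on two-dimensional manifolds}, Fund. Math. 219 (2012), 37--58. Numbering as in arXiv:1712.08114.

\bibitem{ma1} R. Ma\~n\'e, \emph{Characterizations of AS diffeomorphisms}, in: Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977, 389--394.

\bibitem{ma2} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. 229 (1977), 351--370.

\bibitem{ma} R. Ma\~n\'e, \emph{A proof of the $C^1$ stability conjecture}, Publ. Math. IH\'ES 66 (1987), 161--210.

\bibitem{mp} R. Ma\~n\'e, C. Pugh, \emph{Stability of endomorphisms}, in: Dynamical Systems, Warwick 1974, Lecture Notes in Math. 468, Springer, 1975, 175--184.

\bibitem{dM} W. de Melo, \emph{Structural stability of diffeomorphisms on two-manifolds}, Invent. Math. 21 (1973), 233--246.

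\bibitem{prz1} F. Przytycki, \emph{Anosov endomorphisms}, Studia Math. 58 (1976), 249--285.

\bibitem{prz} F. Przytycki, \emph{On $\Omega$-stability and structural stability of endomorphisms satisfying Axiom A}, Studia Math. 60 (1977), 61--77.

\bibitem{robbin} J. Robbin, \emph{A structural stability theorem}, Ann. of Math. 94 (1971), 447--493.

\bibitem{rob} C. Robinson, \emph{Structural stability of $C^1$ diffeomorphisms}, J. Differential Equations 22 (1976), 28--73.

\bibitem{sh} M. Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. 91 (1969), 175--199.

\bibitem{tik} S. Tikhomirov, \emph{Discontinuous generalized hyperbolicity and structural stability}, arXiv:2610.04179 (2026).

\end{thebibliography}

\end{document}
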